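\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\NN}{\mathcal N}
\newcommand{\I}{\mathcal I}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\RR}{\mathcal R}
\newcommand{\PP}{\mathcal P}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ep}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ft}{\widehat}
\newcommand{\cj}{\overline}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[A.s.\ GWP for the cubic NLS on $\T^2$]
{Almost sure global well-posedness for the cubic Schr\"odinger equation on $\T^2$ at and slightly below $L^2$}
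\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing cubic nonlinear Schr\"odinger equation on $\T^2$ with random initial data in the scaling-critical space $L^2(\T^2)$. We prove almost sure global well-posedness for the randomisation of every $L^2$ function whose Fourier coefficients are $O(|n|^{-\alpha})$ for some $\alpha>\frac12$. The mass is arbitrary, no regularity beyond $L^2$ is assumed, and no invariant measure is used. For the Wick ordered equation, the result extends to data whose mass diverges sufficiently slowly. The main new estimate shows that a random free wave interacts weakly with any three other waves, even if these depend on it.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the defocusing cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
\begin{cases}
i\partial_tu+\Delta u=|u|^2u,\\
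u|_{t=0}=u_0,
\end{cases}
\qquad (t,x)\in\R\times\T^2,
\end{equation}
where $\T^2=(\R/2\pi\Z)^2$ carries the normalised Lebesgue measure. The mass $\|u(t)\|_{L^2}^2$ is conserved, and $L^2$ is the critical space for scaling. We write $S(t)=e^{it\Delta}$.

Bourgain \cite{B93} proved that \eqref{NLS} is locally well-posed in $H^s(\T^2)$ for $s>0$. Almost conservation laws give global solutions for $s>\frac35$; see \cite{Sch} and the references there. Herr and Kwak obtained global well-posedness for all $s>0$, first for small mass \cite{HK1} and then, using Dodson's theorem on $\R^2$ \cite{Dod}, for arbitrary mass \cite{HK2}. At $s=0$ the torus differs from the plane. The $L^4$ Strichartz estimate fails by a logarithm, the problem cannot be solved by iteration \cite{Kis}, and the solution map is not uniformly continuous on bounded subsets of $L^2$ \cite{HK2}.

Random data without positive regularity were first treated by Bourgain \cite{B96}, who constructed global solutions of the renormalised equation for the Gaussian free field. Deng, Nahmod and Yue \cite{DNY2} constructed local solutions for the Gaussian series $\sum g_n\jb n^{-\alpha}e^{in\cdot x}$ in the whole probabilistically subcritical range $\alpha>\frac12$. Global arguments that need no invariant measure are known for the cubic NLS on the circle \cite{CO} and for the cubic wave equation \cite{BT}. For \eqref{NLS}, to our knowledge, the global results for random data outside $\bigcup_{s>0}H^s$ all rest on the invariance of a Gibbs measure. Such a measure gives probability zero to $L^2(\T^2)$. Our aim is to construct global solutions for random data in the critical space itself.

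\subsection{Almost sure global well-posedness in $L^2$}

Let $\{g_n\}_{n\in\Z^2}$ be independent complex random variables such that
\[
\E[g_n]=0\qquad\text{and}\qquad \sup_n\E|g_n|^p<\infty\quad\text{for every }p<\infty.
\]
Gaussian variables, random signs and random phases are examples. We consider the data
\begin{equation}\label{data}
u_0^\omega(x)=\sum_{n\in\Z^2}a_ng_n(\omega)e^{in\cdot x},
\qquad |a_n|\les\jb n^{-\alpha}.
\end{equation}
The space $Y^s_c(I)\subset C(I;H^s(\T^2))$ below is the usual solution space, recalled in Subsection \ref{sub:det}. A sequence of \emph{mollifiers} is a sequence $\rho_k\in C^\infty(\T^2)$ which is bounded in $L^1$ and satisfies $\ft\rho_k(n)\to1$ for each $n$.

\begin{theorem}\label{thm:L2}
Let $\frac12<\alpha\le1$ and $0<s<\frac{2\alpha-1}{16}$. Let $u_0^\omega$ be as in \eqref{data}, with $\sum|a_n|^2<\infty$. Then, almost surely, \eqref{NLS} has a unique global solution
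$u\in C(\R;L^2(\T^2))\cap L^4_{\rm loc}(\R\times\T^2)$
with $u(0)=u_0^\omega$ such that
\[
e^{2it\|u_0^\omega\|_{L^2}^2}\,u(t)-S(t)u_0^\omega\in Y^s_c(I)
\]
for every compact interval $I$. For any mollifiers $\rho_k$, the smooth solutions with data $\rho_k*u_0^\omega$ converge to $u$ in $C(I;L^2(\T^2))$.
\end{theorem}

\begin{remark}
If $(a_n)\in\ell^2$ and $|a_n|$ is a nonincreasing function of $|n|$, then $|a_n|\les\jb n^{-1}$. Hence the theorem applies to every centred complex Gaussian measure on $L^2(\T^2)$ whose covariance is a nonincreasing function of $-\Delta$.

The bound in \eqref{data} implies no regularity beyond $L^2$, not even a logarithmic one. Given any weight $w(n)\to\infty$, choose disjoint dyadic annuli on the $j$-th of which $w\ge4^j$. Put $a_n=2^{-j}|n|^{-1}$ on that annulus and $a_n=0$ outside the annuli. If $|g_n|=1$, then Theorem \ref{thm:L2} applies, although $\sum w(n)|\ft{u_0^\omega}(n)|^2=\infty$.
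\end{remark}

\subsection{Initial data of infinite mass}

Define
\[
\NN(u_1,u_2,u_3)=u_1\cj{u_2}u_3-\jb{u_1,u_2}u_3-\jb{u_3,u_2}u_1,
\qquad \NN(u)=\NN(u,u,u),
\]
where $\jb{f,h}=\int_{\T^2}f\cj h$. For finite mass, multiplication by $e^{2it\|u_0\|_{L^2}^2}$ turns \eqref{NLS} into the Wick ordered equation
\begin{equation}\label{WNLS}
i\partial_tu+\Delta u=\NN(u),\qquad u|_{t=0}=\phi.
\end{equation}
This equation can be posed for infinite mass. For dyadic $N\ge1$, let $P_{\le N}$ be the projection onto the frequencies in $[-N,N]^2$. Let $P_{>N}=1-P_{\le N}$, $P_1=P_{\le1}$, and $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge 2$. We call $u=S(t)\phi+v$ a \emph{solution of \eqref{WNLS}} on a compact interval $I\ni0$ if $v\in Y^s_c(I)$ and
\begin{equation}\label{sol}
v(t)=-i\lim_{R\to\infty}\int_0^tS(t-t')\NN(P_{\le R}u(t'))\,dt'
\qquad\text{in }Y^s(I).
\end{equation}

\begin{theorem}\label{thm:inf}
Let $\alpha$ and $s$ be as in Theorem \ref{thm:L2}. There is a nondecreasing function $\mm$, depending only on $s$, with $\mm(N)\to\infty$ as $N\to\infty$ and with the following property. If $u_0^\omega$ is as in \eqref{data} and
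\[
\sum_{n\in[-N,N]^2}|a_n|^2\les\mm(N)\qquad\text{for all dyadic }N,
\]
then, almost surely, \eqref{WNLS} has a unique global solution with data $u_0^\omega$. For any mollifiers $\rho_k$ and any compact interval $I$, it is the limit in $C(I;H^{-s})$ of the smooth solutions with data $\rho_k*u_0^\omega$.
\end{theorem}

The function $\mm$ is not explicit, because it depends on constants that come from the compactness argument of \cite{HK2}. In particular, we make no claim about the coefficients $a_n=\jb n^{-\alpha}$ with $\alpha\le1$.

\subsection{A deterministic criterion}

Both theorems follow from a deterministic statement. For $\tau\in\Z$, let $\Gamma_\tau$ be the set of lattice quadruples
\begin{equation}\label{Gamma}
(n_1,n_2,n_3,n_4)=(n_1,\,n_1+k,\,n_1+k+l,\,n_1+l),
\qquad k,l\ne0,\quad k\cdot l=\tau,
\end{equation}
and let
\[
\Lambda_\tau(\phi_1,\dots,\phi_4)
=\sum_{\Gamma_\tau}\ft\phi_1(n_1)\cj{\ft\phi_2(n_2)}\ft\phi_3(n_3)\cj{\ft\phi_4(n_4)}
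-\mathbf 1_{\tau=0}\sum_n\ft\phi_1(n)\cj{\ft\phi_2(n)}\ft\phi_3(n)\cj{\ft\phi_4(n)}.
\]
On $\Gamma_\tau$ we have $|n_1|^2-|n_2|^2+|n_3|^2-|n_4|^2=2\tau$. Therefore
\begin{equation}\label{expand}
\big\langle\NN(S(t)\phi_1,S(t)\phi_2,S(t)\phi_3),S(t)\phi_4\big\rangle
=\sum_\tau e^{-2i\tau t}\Lambda_\tau(\phi_1,\dots,\phi_4).
\end{equation}
A \emph{$K$-square} is a translate of $[-K,K]^2$ by a lattice vector. For dyadic $K$, set
\[
q_K(\phi)=\sup|\Lambda_\tau(P_K\phi,\phi_2,\phi_3,\phi_4)|.
\]
The supremum is over all $\tau\in\Z$ and all $\phi_2,\phi_3,\phi_4$ of unit $L^2$ norm, each with Fourier support in some $K$-square.

\begin{theorem}\label{thm:det}
Let $0<s\le\frac14$. There is a nondecreasing unbounded function $\mm$ on the dyadic integers, with $1\le\mm(N)\le1+\log N$, such that the following holds. Suppose that a distribution $\phi$ satisfies
\begin{equation}\label{hyp}
\lim_{K\to\infty}K^{4s}q_K(\phi)=0
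\qquad\text{and}\qquad
\|P_{\le N}\phi\|_{L^2}\le\mm(N)\ \text{ for all large }N.
\end{equation}
Then \eqref{WNLS} has a unique global solution $u=S(t)\phi+v$. If $\rho_k$ are mollifiers and $u^k$ is the smooth solution with data $\rho_k*\phi$, then $u^k-S(t)(\rho_k*\phi)\to v$ in $Y^s(I)$ for every compact interval $I$.
\end{theorem}

The Strichartz estimate gives $q_K(\phi)\les\log(2K)\|P_K\phi\|_{L^2}$. Thus \eqref{hyp} holds on $H^\sigma$ for $\sigma>4s$. Our main estimate, Proposition \ref{prop:random}, shows that $q_K(u_0^\omega)$ decays like a power of $K$, even though $\|P_Ku_0^\omega\|_{L^2}$ need not decay at any prescribed rate.

We now describe the global argument. We cut the free wave $S(t)\phi$ at a frequency $N$. Its low part is added to $v$, and the sum is compared with a smooth solution of large mass. By \cite{HK2}, that solution is under control for a time of order $1/\log N$. The high part of the free wave is a perturbation of size $N^{-\eta}$ for some $\eta>0$. After one step we multiply $N$ by a constant that depends only on the mass. As in \cite{HK1,HK2}, the time steps then form a divergent harmonic series.

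During this iteration, the nonlinear part of the solution depends on all the $g_n$ and may have mass of order one at frequency $N$. Hence the smallness of the perturbation can come neither from independence nor from the regularity of the other factors. This is why $q_K$ involves a supremum over three arbitrary functions.

\begin{remark}
The condition $\alpha>\frac12$ is sharp for the decay of $q_K$. Take $|g_n|=1$, $a_{(j,0)}=j^{-1/2}(\log j)^{-1}$ for $j\ge2$, and $a_n=0$ otherwise. The rectangles with vertices $(j,0),(j,1),(0,1),(0,0)$ give $q_K(u_0^\omega)\ge\|P_Ku_0^\omega\|_{L^2}\sim1/\log K$. Our method therefore does not cover the randomisation of an arbitrary $L^2$ function.
\end{remark}

The paper is organised as follows. Section \ref{sec:tools} recalls the results we use and proves the decay of $q_K(u_0^\omega)$. Section \ref{sec:local} contains the trilinear estimates and the perturbation theory. The three theorems are proved in Section \ref{sec:global}.

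\section{Deterministic and probabilistic estimates}\label{sec:tools}

\subsection{Deterministic estimates}\label{sub:det}

For a compact interval $I$ and $f:I\to\mathbb C$, let
\[
\|f\|_{V^2(I)}^2=\sup_I|f|^2+\sup_{t_0<\dots<t_J\text{ in }I}\ \sum_{j=1}^J|f(t_j)-f(t_{j-1})|^2.
\]
Following \cite{HTT}, define
\[
\|u\|_{Y^s(I)}^2=\sum_n\jb n^{2s}\big\|e^{it|n|^2}\ft u(t,n)\big\|_{V^2(I)}^2,
\qquad Y^s_c(I)=Y^s(I)\cap C(I;H^s).
\]
We write $Y=Y^0$. The $Y^s$ norm dominates the $L^\infty_tH^s_x$ norm, and $\|S(t)\phi\|_{Y^s}=\|\phi\|_{H^s}$. Its square is additive over disjoint sets of frequencies. For $I=[a,b]$, we put
\[
\I F(t)=\int_a^tS(t-t')F(t')\,dt'.
\]

\begin{lemma}[{\cite[Proposition 2.11]{HTT}, \cite[Lemma 4.3]{HK1}}]
For $F\in L^1(I;L^2)$,
\begin{equation}\label{dual}
\|\I F\|_{Y(I)}\les\sup_{\|w\|_{Y(I)}\le1}\Big|\int_I\jb{F,w}\,dt\Big|.
\end{equation}
If $u$ has Fourier support in an $L$-square, then
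\begin{equation}\label{Str}
\|u\|_{L^4(I\times\T^2)}\les\big(1+|I|\log(2L)\big)^{1/4}\|u\|_{Y(I)}.
\end{equation}
\end{lemma}

In \cite{HK1}, \eqref{Str} is stated for $|I|\le1/\log L$; the general case follows by subdividing $I$.

The next result is the uniform short-time bound behind the large data theorem of Herr and Kwak. They derive it from an inverse Strichartz inequality and from \cite{Dod}. We need it only for trigonometric polynomials, whose solutions are smooth and global. It is the only large data estimate that we use.

\begin{proposition}[\cite{HK2}]\label{prop:HK}
For every $M>0$ there are $c(M)\in(0,\frac12]$ and $C(M)<\infty$ with the following property. If $N\ge4$ is dyadic, $U_0=P_{\le N}U_0$ and $\|U_0\|_{L^2}\le M$, then the solution $U$ of \eqref{NLS} with data $U_0$ satisfies
\[
\|U\|_{L^4([0,\,c(M)/\log N]\times\T^2)}\le C(M).
\]
\end{proposition}

The same bound holds for \eqref{WNLS}, since the gauge transformation does not change $|U|$.

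We also need to count lattice points, uniformly in the position of the squares that contain them. The following divisor bound is taken from \cite{DNY1}.

\begin{lemma}\label{lem:div}
Let $0\ne m\in\Z[i]$, $a_0,b_0\in\mathbb C$ and $R\ge1$. There are $O_\ep(R^\ep)$ pairs $(a,b)\in\Z[i]^2$ with $ab=m$, $|a-a_0|\le R$ and $|b-b_0|\le R$.
\end{lemma}

\begin{proof}
Assume $|a_0|\ge|b_0|$. If $|a_0|\les R^4$, then $|m|\les R^8$ and the usual divisor bound applies. Suppose that $|a_0|\gg R^4$. Three distinct values of $a$ would have pairwise greatest common divisors of modulus at most $2R$. Their least common multiple would then have modulus $\gtrsim|a_0|^3R^{-3}$, which contradicts $|m|\les|a_0|^2$.
\end{proof}

\begin{lemma}\label{lem:count}
Let $k$ and $l$ be nonzero lattice vectors, each restricted to a fixed $2K$-square, and subject to $k\cdot l=\tau$. The following bounds are uniform in $\tau$ and in the squares.
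\begin{enumerate}
\item[\rm(i)] If $k+l$ or $k-l$ is prescribed, there are $O_\ep(K^\ep)$ pairs $(k,l)$.
\item[\rm(ii)] There are $O_\ep(K^\ep)$ pairs with $k\parallel l$.
\item[\rm(iii)] Given a line with direction $d$, there are $O_\ep(K^{1+\ep})$ pairs such that $l$ lies on the line and $k\cdot d\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $\Z^2$ with $\Z[i]$. Part (i) follows from Lemma \ref{lem:div} and the identity $|k+l|^2-|k-l|^2=4\tau$. In (ii) we have $\cj kl=\tau\ne0$, so Lemma \ref{lem:div} applies again.

For (iii), note that each $l$ admits $O(K)$ values of $k$. We may thus assume that the line contains two lattice points of the square, and take $d\in\Z^2$ with $|d|\les K$. By symmetry, let $d_2\ne0$. At most one $l$ on the line has $l_2=0$, and we discard it. Fix $k_1$, in one of $O(K)$ ways. In the identity
\[
(k\cdot d)\,l_2=d_2\tau+k_1(d_1l_2-d_2l_1),
\]
the right side is now fixed, because $d_1l_2-d_2l_1$ is constant on the line. The two factors on the left are nonzero integers in intervals of length $O(K^2)$. By Lemma \ref{lem:div}, they take $O(K^\ep)$ values. They determine $k_2$ and $l$.
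\end{proof}

\subsection{Probabilistic estimates}

We write $\|\cdot\|$ for the operator norm of a matrix. The next lemma is a standard iteration of the noncommutative Khintchine inequality; see \cite{HP}, and \cite{DNY2} for estimates of this type in dispersive equations.

\begin{lemma}\label{lem:NCK}
Let $h_{rcnn'}$ be a deterministic array in which each index takes at most $D$ values, and suppose that $h_{rcnn'}=0$ when $n=n'$. Let $\sigma$ be the largest norm of the four matrices obtained by adjoining each of $n,n'$ either to the row index $r$ or to the column index $c$. Then the matrix $H_{rc}=\sum_{n,n'}h_{rcnn'}g_n\cj{g_{n'}}$ satisfies
\[
(\E\|H\|^p)^{1/p}\les_{p,\ep}D^\ep\sigma
\qquad\text{for all } 1\le p<\infty,\ \ep>0.
\]
\end{lemma}

\begin{proof}
Let $A_n$ be matrices with $D^{O(1)}$ rows and columns. Symmetrise with independent signs, and apply the matrix Khintchine inequality \cite[Theorem 1.5]{Tro} conditionally on $(g_n)$. Since $\max_n|g_n|$ is $O(D^\ep)$ in every $L^p$, we get
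\[
\Big(\E\Big\|\sum_ng_nA_n\Big\|^p\Big)^{1/p}
\les D^\ep\max\Big(\Big\|\sum_nA_nA_n^*\Big\|^{1/2},\ \Big\|\sum_nA_n^*A_n\Big\|^{1/2}\Big).
\]
The two quantities on the right are the norms of the block row and the block column formed from the $A_n$. By decoupling \cite[Theorem 3.1.1]{dlPG}, we may replace $(g_{n'})$ in $H$ by an independent copy. Now apply the displayed inequality to each of the two families in turn.
\end{proof}

\subsection{Properties of the random initial data}

\begin{proposition}\label{prop:random}
Let $\frac12<\alpha\le1$, let $u_0^\omega$ be as in \eqref{data}, and assume that $\sum_{n\in[-K,K]^2}|a_n|^2\les\log(2K)$. Then, for every $\kappa<\frac{2\alpha-1}4$, almost surely
\[
\lim_{K\to\infty}K^\kappa q_K(u_0^\omega)=0.
\]
\end{proposition}

We have to bound a random trilinear form. Regarding it as a matrix gives no gain. Instead, we apply the Cauchy--Schwarz inequality in one variable and regroup the four variables that remain. This device comes from the refutation of random constraint satisfaction problems \cite{CGL,BM}.

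\begin{proof}
Fix $K$, an integer $\tau$, and $K$-squares $C_2,C_3,C_4$. Let $C_1$ be the set of frequencies of $P_K$, and put
\[
\RR=\Gamma_\tau\cap(C_1\times C_2\times C_3\times C_4),
\qquad b_n=a_ng_n,\qquad b_*=\max_{n\in C_1}|b_n|.
\]
Then $b_*$ is $O(K^{-\alpha+\ep})$ in every $L^p(\Omega)$, and it bounds the diagonal sum in $\Lambda_0$. It remains to study
\[
X_\RR=\sup_{\|y_j\|_{\ell^2}\le1}\Big|\sum_\RR b_{n_1}y_2(n_2)y_3(n_3)y_4(n_4)\Big|.
\]

\smallskip\noindent
$\bullet$ \textbf{Step 1: Reduction to a single set $\RR$.}
Let $c_j$ be the centre of $C_j$, and write $n_j=c_j+m_j$ for $j=2,3,4$. The variable $X_\RR$ depends only on the set of admissible $(n_1,m_2,m_3,m_4)$. We claim that only $K^{O(1)}$ such sets occur as $\tau,c_2,c_3,c_4$ vary.

The conditions $n_1+n_3=n_2+n_4$, $k\ne0$ and $l\ne0$ read
\[
n_1+m_3-m_2-m_4=c_2+c_4-c_3,\qquad n_1-m_2\ne c_2,\qquad n_1-m_4\ne c_4.
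\]
The left sides are $O(K)$, so each condition defines one of $O(K^2)$ sets. Put $k_0=m_2-n_1$ and $l_0=m_4-n_1$. The last condition, $(c_2+k_0)\cdot(c_4+l_0)=\tau$, says that $(k_0,l_0,k_0\cdot l_0)\in\R^5$ lies on an affine hyperplane. There are $O(K^4)$ such points. Those on a given hyperplane are exactly those in the affine span of at most five of them. This proves the claim.

It therefore suffices to show that, uniformly in $\RR$,
\begin{equation}\label{moment}
\|X_\RR\|_{L^p(\Omega)}\les_{p,\ep}K^{\frac{1-2\alpha}4+\ep}
\qquad\text{for all }p<\infty,\ \ep>0.
\end{equation}
Indeed, the maximum over $K^{O(1)}$ sets costs $K^{O(1/p)}$, and the Borel--Cantelli lemma then gives the proposition.

\smallskip\noindent
$\bullet$ \textbf{Step 2: The Cauchy--Schwarz inequality.}
By Lemma \ref{lem:count}(ii), the quadruples with $k\parallel l$ contribute $O(K^\ep b_*)$. We remove them from $\RR$. By the Cauchy--Schwarz inequality in $n_3$, the squared modulus of the remaining sum is at most
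\begin{equation}\label{CS}
\sum b_{n_1}\cj{b_{n_1'}}\,y_2(n_2)y_4(n_4)\cj{y_2(n_2')y_4(n_4')}.
\end{equation}
Here we sum over the pairs $(n_1,n_2,n_3,n_4)$, $(n_1',n_2',n_3,n_4')$ in $\RR$ with the same third entry. Let $k',l'$ be the sides of the second quadruple, as in \eqref{Gamma}.

By Lemma \ref{lem:count}(i), each of the pairs $(n_1,n_3)$ and $(n_2,n_4)$ determines an element of $\RR$ up to $O(K^\ep)$ choices. Hence the terms of \eqref{CS} with $n_1=n_1'$ contribute
\[
\les K^\ep b_*^2\sum_\RR|y_2(n_2)|^2|y_4(n_4)|^2\les K^{2\ep}b_*^2.
\]

Among the pairs with $n_1\ne n_1'$, let $\PP$ consist of those with
\begin{equation}\label{trans}
k\nparallel k'\qquad\text{and}\qquad l\nparallel l'.
\end{equation}
Since $k\nparallel l$ and $k'\nparallel l'$, every other pair satisfies $k\nparallel l'$ and $l\nparallel k'$. Interchanging the names of $n_2'$ and $n_4'$ turns this into \eqref{trans}. The argument below is unaffected by that interchange, so we treat only $\PP$.

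The contribution of $\PP$ to \eqref{CS} is at most $\|H\|$, where $H$ has rows $(n_2,n_2')$, columns $(n_4,n_4')$, and entries
\[
\sum_{n_1\ne n_1'}\mathbf 1_{\PP}\,a_{n_1}\cj{a_{n_1'}}\,g_{n_1}\cj{g_{n_1'}}.
\]

\smallskip\noindent
$\bullet$ \textbf{Step 3: The norm of $H$.}
We use two counting facts.
\begin{enumerate}
\item[(a)] Each of $(n_1,n_2,n_1',n_2')$ and $(n_1,n_4,n_1',n_4')$ determines an element of $\PP$.
\item[(b)] If one of $(n_2,n_2')$, $(n_4,n_4')$ and one of $n_1$, $n_1'$ are prescribed, then $O(K^{1+\ep})$ elements of $\PP$ remain.
\end{enumerate}
For (a), suppose that $n_1,n_2,n_1',n_2'$ are given. Then $k$ and $k'$ are known, and
\[
(n_3-n_2)\cdot k=\tau,\qquad (n_3-n_2')\cdot k'=\tau.
\]
These equations determine $n_3$, by \eqref{trans}. For (b), suppose that $n_2,n_2',n_1'$ are given. The second equation confines $l=n_3-n_2$ to a line whose direction $d$ is perpendicular to $k'$. By \eqref{trans}, $k\cdot d\ne0$. Since $(k,l)$ determines the element of $\PP$, Lemma \ref{lem:count}(iii) applies. The other cases of (a) and (b) are symmetric.

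We now estimate the four matrices in Lemma \ref{lem:NCK}. Suppose first that both $n_1$ and $n_1'$ are adjoined to the column index. By (a), each column has at most one nonzero entry, so the rows are orthogonal. By (b), the squared $\ell^2$ norm of a row is
\[
\les\sum_{n_1'\in C_1}|a_{n_1'}|^2\,K^{1+\ep}K^{-2\alpha}\les K^{1-2\alpha+2\ep}.
\]
This matrix thus has norm $O(K^{\frac12-\alpha+\ep})$. The case in which both are adjoined to the row index is symmetric. In the two remaining cases, (b) shows that every row and every column has $O(K^{1+\ep})$ nonzero entries, each of size $O(K^{-2\alpha})$. Schur's test gives the smaller bound $O(K^{1-2\alpha+\ep})$.

By Lemma \ref{lem:NCK}, $\|H\|$ is $O(K^{\frac12-\alpha+\ep})$ in every $L^p(\Omega)$, for every $\ep>0$. This proves \eqref{moment}.
\end{proof}

\section{Local theory on $\T^2$}\label{sec:local}

This section is deterministic. We fix $0<s\le\frac14$ and put $\eta=s^2/12$. Implicit constants may depend on $s$. Let $\QQ$ be the space of distributions $\phi$ such that
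$K^{4s}q_K(\phi)+K^{-\eta}\|P_K\phi\|_{L^2}\to0$ as $K\to\infty$, with the norm
\[
\|\phi\|_\QQ=\sup_K\big(K^{4s}q_K(\phi)+K^{-\eta}\|P_K\phi\|_{L^2}\big).
\]
Then $C^\infty(\T^2)\subset\QQ\subset H^{-s}$, and \eqref{hyp} implies $\phi\in\QQ$. For $\phi\in\QQ$, as $N\to\infty$,
\begin{equation}\label{tail}
\|P_{>N}\phi\|_\QQ\to0\qquad\text{and}\qquad N^{-\eta}\|P_{\le N}\phi\|_{L^2}\to0.
\end{equation}
The seminorm $q_K$ is translation invariant, so $q_K(\rho*\phi)\le\|\rho\|_{L^1}q_K(\phi)$. It follows that $\rho_k*\phi\to\phi$ in $\QQ$ for any mollifiers $\rho_k$.

\subsection{Trilinear estimates}

Let $N\ge4$ be dyadic and let $|I|\le1/\log N$. Put $Q_N=P_{\le N}$ and $Q_K=P_K$ for dyadic $K>N$. Define
\begin{gather*}
\|f\|_{H_N}^2=\sum_{K\ge N}(K/N)^{2s}\|Q_Kf\|_{L^2}^2,
\qquad
\|u\|_{Z_N}^2=\sum_{K\ge N}(K/N)^{2s}\|Q_Ku\|_{Y(I)}^2,\\
\|u\|_{W_N}=\sum_{K\ge N}(K/N)^{s/4}\|Q_Ku\|_{L^4(I\times\T^2)}.
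\end{gather*}
For fixed $N$, the first two norms are equivalent to those of $H^s$ and $Y^s(I)$. All constants below are independent of $N$.

If $u$ has Fourier support in an $L$-square with $L\ge N$, then \eqref{Str} gives
\begin{equation}\label{Str2}
\|u\|_{L^4}\les(L/N)^{s/8}\|u\|_Y.
\end{equation}
The projections $Q_K$ are uniformly bounded on $L^4$. Thus $\|Q_Ku\|_{L^4}$ is controlled both by $\|u\|_{L^4}$ and by $(K/N)^{-7s/8}\|u\|_{Z_N}$, and so
\begin{equation}\label{W}
\|u\|_{L^4}\le\|u\|_{W_N}\les\|u\|_{Z_N},
\qquad
\|u\|_{W_N}\les\|u\|_{L^4}^{1/2}\|u\|_{Z_N}^{1/2}.
\end{equation}
We prove the estimates below for functions with bounded Fourier support. They extend by density.

The first lemma is a variant of the trilinear estimate in \cite{HK1}.

\begin{lemma}\label{lem:tri}
We have
\begin{align}
\|\I\NN(u_1,u_2,u_3)\|_Y&\les\min_j\ \|u_j\|_Y\prod_{i\ne j}\|u_i\|_{W_N},\label{tri1}\\
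\|\I\NN(u_1,u_2,u_3)\|_{Z_N}&\les\sum_j\|u_j\|_{Z_N}\prod_{i\ne j}\|u_i\|_{W_N}.\label{tri2}
\end{align}
\end{lemma}

\begin{proof}
The order of the inputs plays no role. Let $K_2,K_3\ge N$ and $L=\max(K_2,K_3)$. Split $u_1$ and a test function $w$ according to a tiling of $\Z^2$ by $L$-squares. Each piece of one interacts with $O(1)$ pieces of the other. Since $|\jb{\NN(f_1,f_2,f_3),f_4}|\le3\prod\|f_j\|_{L^4_x}$, \eqref{Str2} and the Cauchy--Schwarz inequality give
\[
\Big|\int_I\jb{\NN(u_1,Q_{K_2}u_2,Q_{K_3}u_3),w}\,dt\Big|
\les(L/N)^{s/4}\|u_1\|_Y\|w\|_Y\|Q_{K_2}u_2\|_{L^4}\|Q_{K_3}u_3\|_{L^4}.
\]
Summing over $K_2,K_3$ and using \eqref{dual}, we obtain \eqref{tri1}.

For \eqref{tri2}, we test against $w$ with
\begin{equation}\label{test}
\sum_{K\ge N}(K/N)^{-2s}\|Q_Kw\|_Y^2\le1.
\end{equation}
Decompose all four functions into blocks. Apply the preceding bound with an input of highest block, say $Q_{K_1}u_1$, in the role of $u_1$. The block of $w$ satisfies $K_4\le4K_1$. Since $s>0$, Schur's test gives
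\begin{equation}\label{schur}
\sum_{K_4\le4K_1}\|Q_{K_1}u_1\|_Y\|Q_{K_4}w\|_Y\les\|u_1\|_{Z_N}.
\end{equation}
This proves \eqref{tri2}.
\end{proof}

Next we pass from free waves, which define $q_K$, to functions in $Y$.

\begin{lemma}\label{lem:transfer}
Let $|I|\le1$ and $L\ge K$. Let $u_1=S(t)P_K\phi$, and let each of $u_2,u_3,u_4\in Y(I)$ have Fourier support in an $L$-square. Then
\[
\Big|\int_I\jb{\NN(u_1,u_2,u_3),u_4}\,dt\Big|
\les(L/K)^3\log^3(2K)\,q_K(\phi)\prod_{j=2}^4\|u_j\|_Y.
\]
The same bound holds if the three inputs of $\NN$ are permuted.
\end{lemma}

\begin{proof}
By splitting into $K$-squares, we may assume that $L=K$. Normalise $\|u_j\|_Y=1$ for $j=2,3,4$. Let $J$ be the interval of length $2\pi$ with the same centre as $I$. Extend $u_2,u_3,u_4$ by zero to $J$, and expand them in time:
\[
u_j(t)=\sum_{m\in\Z}e^{imt}S(t)\phi_{j,m}.
\]
A function $f\in V^2(I)$, extended by zero, satisfies $\int|f(t+h)-f(t)|^2dt\les|h|\,\|f\|_{V^2}^2$. By Plancherel's theorem, $\sum_{|m|\sim\mu}\|\phi_{j,m}\|_{L^2}^2\les\mu^{-1}$ for dyadic $\mu$. Hence
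\begin{equation}\label{l1}
\sum_{|m|\le K^{10}}\|\phi_{j,m}\|_{L^2}\les\log(2K),
\end{equation}
while the part of $u_j$ with $|m|>K^{10}$ is $O(K^{-5})$ in $L^2_{t,x}$. Both parts are $O(K\log(2K))$ in $L^\infty_{t,x}$.

Testing $\Lambda_0$ on three exponentials shows that every Fourier coefficient of $P_K\phi$ has modulus at most $q_K(\phi)$. Thus $\|u_1\|_{L^\infty}\les K^2q_K(\phi)$. By H\"older's inequality, all terms that contain a part with $|m|>K^{10}$ are $O(q_K(\phi))$.

For fixed $m_2,m_3,m_4$, integration of \eqref{expand} against $e^{i(m_3-m_2-m_4)t}$ over $J$ leaves at most one value of $\tau$. The result is bounded by $2\pi q_K(\phi)\prod_j\|\phi_{j,m_j}\|_{L^2}$, and we sum using \eqref{l1}. The last assertion follows from the symmetries
\[
\Lambda_\tau(\phi_1,\phi_2,\phi_3,\phi_4)=\Lambda_\tau(\phi_3,\phi_2,\phi_1,\phi_4)
=\cj{\Lambda_{-\tau}(\phi_2,\phi_1,\phi_4,\phi_3)}.\qedhere
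\]
\end{proof}

We call an input \emph{regular} if it is measured in $Z_N$. We call it \emph{rough} if it equals $S(t)\psi$ with $\psi=P_{>N}\psi\in\QQ$ and is measured by $\|\psi\|_\QQ$.

\begin{lemma}\label{lem:rough}
Suppose that each of $u_1,u_2,u_3$ is regular or rough, with norm at most one, and that at least one of them is rough. Then
\[
\|\I\NN(u_1,u_2,u_3)\|_{Z_N}\les N^{-\eta}.
\]
\end{lemma}

\begin{proof}
Test against $w$ satisfying \eqref{test}, and decompose into blocks. Relabel the inputs so that their blocks satisfy $K_1\ge K_2\ge K_3$. The block of $w$ satisfies $K_4\le4K_1$. Let $K>N$ be the largest block of a rough input. In $Y$, a block $K_j$ has norm at most $K_j^\eta$ if it is rough, and at most $(K_j/N)^{-s}$ if it is regular.

\smallskip\noindent
$\bullet$ \textbf{Case 1: $K=K_1$.}
Lemma \ref{lem:transfer}, with $L=4K$, bounds the term by
\[
\log^3(2K)\,K^{-4s}K^{2\eta}K^s\les K^{-2s}.
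\]
There are $O(\log^3K)$ choices for the other blocks. The sum over $K>N$ is $O(N^{-\eta})$.

\smallskip\noindent
$\bullet$ \textbf{Case 2: $K<K_1$.}
Then $u_1$ is regular and $N<K\le L:=K_2$. Split $Q_{K_1}u_1$ and $Q_{K_4}w$ into $L$-squares, as in Lemma \ref{lem:tri}. We claim that the term is
\begin{equation}\label{case2}
\les L^{-3\eta}\|Q_{K_1}u_1\|_Y\|Q_{K_4}w\|_Y.
\end{equation}
The logarithms and the $Y$ norms of the rough blocks cost at most $L^{3\eta}$. If $L/K\le L^{s/2}$, then Lemma \ref{lem:transfer} gives the gain
\[
(L/K)^3K^{-4s}\le(L/K)^4L^{-4s}\le L^{-2s}\le L^{-6\eta}.
\]
If $L/K>L^{s/2}$, then $u_2$ is regular. We use H\"older's inequality and \eqref{Str}, and gain
\[
\|Q_Lu_2\|_Y\le(L/N)^{-s}\le(L/K)^{-s}\le L^{-s^2/2}=L^{-6\eta}.
\]
This proves \eqref{case2}. We sum over $K_1,K_4$ by \eqref{schur}, and then over $K_3\le L$ and $L>N$.
\end{proof}

By Lemmas \ref{lem:tri} and \ref{lem:rough} and by \eqref{tail}, the limit in \eqref{sol} exists for all $\phi\in\QQ$ and $v\in Y^s$, and it is continuous in time. Longer intervals are handled by subdivision. We denote this limit by $\I\NN(u)$. Fix $N$, and put
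\begin{equation}\label{split}
\zeta=S(t)P_{>N}\phi,\qquad y=u-\zeta=S(t)P_{\le N}\phi+v.
\end{equation}
On an interval $I=[a,b]$, equation \eqref{WNLS} becomes
\begin{equation}\label{yeq}
y=S(t-a)y_0-i\I\NN(y+\zeta),\qquad y_0=y(a).
\end{equation}

\subsection{Uniqueness and stability}

\begin{lemma}\label{lem:pert}
There is a constant $C_0$, and for every $A\ge1$ there are $\ep_0(A)>0$ and $C_1(A)$, such that the following holds. Let $N^\eta\ge C_0A$ and $|I|\le1/\log N$, and let $\zeta$ be rough with norm at most one. Let $U\in Y^s_c(I)$ with $\|U\|_{Z_N}\le A$, and let $y_0\in H^s$. Suppose that
\[
e:=S(t-a)y_0-i\I\NN(U+\zeta)-U
\]
satisfies $\|e\|_{Z_N}\le\ep_0(A)$. Then \eqref{yeq} has a solution $y\in Y^s_c(I)$ with
\[
\|y-U\|_{Z_N}\le C_1(A)\|e\|_{Z_N}.
\]
Moreover, for any $y_0$, equation \eqref{yeq} has at most one solution with $\|y\|_{Z_N}\le A$.
\end{lemma}

\begin{proof}
Let $0<\gamma\le1$. Suppose that, on a subinterval, $y$ and $\tilde y$ have $Z_N$ norm at most $A+1$ and $W_N$ norm at most $\gamma$. By \eqref{W}, \eqref{tri2} and Lemma \ref{lem:rough},
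\begin{equation}\label{lip}
\|\I\NN(y+\zeta)-\I\NN(\tilde y+\zeta)\|_{Z_N}
\le CA(\gamma+N^{-\eta})\|y-\tilde y\|_{Z_N}
\le\tfrac12\|y-\tilde y\|_{Z_N}
\end{equation}
on that subinterval, provided that $C_0$ is large and $\gamma=\gamma(A)$ is small. By \eqref{W}, a function of $Z_N$ norm at most $A$ has $W_N$ norm at most $\gamma/2$ on each interval of a suitable partition of $I$ into $O_A(1)$ intervals. Applying \eqref{lip} on the intervals of a common partition for two solutions, we obtain uniqueness.

For existence, take such a partition for $U$. On one of its intervals $[a',b']$, the function $w=y-U$ must solve
\[
w=e+S(t-a')\big(w(a')-e(a')\big)-i\I\big[\NN(U+w+\zeta)-\NN(U+\zeta)\big].
\]
Choose $r=r(A)\le1$ so that $\|w\|_{Z_N}\le r$ implies $\|w\|_{W_N}\le\gamma/2$. By \eqref{lip}, the right side is a contraction of this ball as long as
\[
4\|e\|_{Z_N}+2\|w(a')\|_{H_N}\le r.
\]
The norm of the fixed point is at most the left side of this inequality. We start from $w(a)=e(a)$ and repeat the argument $O_A(1)$ times. This is possible if $\ep_0(A)$ is small.
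\end{proof}

\begin{proposition}\label{prop:stab}
Let $\phi\in\QQ$, and let $u=S(t)\phi+v$ solve \eqref{WNLS} on $[0,T]$.
\begin{enumerate}
\item[\rm(i)] There is no other solution with data $\phi$ on $[0,T]$.
\item[\rm(ii)] Let $\phi^k$ be smooth, with $\phi^k\to\phi$ in $\QQ$, and let $S(t)\phi^k+v^k$ be the corresponding smooth solutions. Then $v^k\to v$ in $Y^s([0,T])$.
\item[\rm(iii)] For all dyadic $N\ge4$ and all $t\in[0,T]$,
\begin{equation}\label{mass}
\|P_{\le N}u(t)\|_{L^2}^2\le\|P_{\le N}\phi\|_{L^2}^2
+2\|P_{>N}v(t)\|_{H_N}\Big(\sum_{K>N}(N/K)^{2s}\|P_K\phi\|_{L^2}^2\Big)^{1/2}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{tail}, the function $y$ in \eqref{split} satisfies
\[
\|y\|_{Z_N}\les\|v\|_{Y^s([0,T])}+\|P_{\le N}\phi\|_{L^2}=o(N^\eta).
\]
Fix $N$ and $A\ge1$ such that $\|y\|_{Z_N}\le A\le N^\eta/C_0$ and $\|P_{>N}\phi\|_\QQ\le\frac12$. Divide $[0,T]$ into finitely many intervals of length at most $1/\log N$. This can be done for two solutions at once, so (i) follows from Lemma \ref{lem:pert}.

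For (ii), define $\zeta^k$ and $y^k$ from $\phi^k$ and $v^k$ as in \eqref{split}. Let $[a,b]$ be one of the intervals, and suppose that $y^k(a)\to y(a)$ in $H^s$. This is true for $a=0$. Apply Lemma \ref{lem:pert} with $U=y$, rough wave $\zeta^k$ and data $y^k(a)$. The error $e$ tends to zero by Lemma \ref{lem:rough}. By (i), the solution given by the lemma is $y^k$. Hence $y^k\to y$ in $Y^s([a,b])$, and (ii) follows by induction.

For (iii), take $\phi^k=P_{\le2^k}\phi$. Conservation of mass gives $\|v^k\|_{L^2}^2+2\operatorname{Re}\jb{v^k,S(t)\phi^k}=0$. By (ii) and the inclusion $\QQ\subset H^{-s}$, this identity passes to the limit. It can be written as
\[
\|P_{\le N}u(t)\|_{L^2}^2=\|P_{\le N}\phi\|_{L^2}^2-\|P_{>N}v(t)\|_{L^2}^2-2\operatorname{Re}\jb{P_{>N}v(t),S(t)\phi}.
\]
The Cauchy--Schwarz inequality now gives \eqref{mass}.
\end{proof}

\section{Global theory on $\T^2$}\label{sec:global}

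\subsection{Extension over a logarithmic time interval}

In the next proposition, it is essential that the constants depend neither on $N$ nor on $\phi$.

\begin{proposition}\label{prop:step}
For every integer $m\ge1$, there are positive constants $c_m,\delta_m,A_m$ and $N_m\ge4$ with the following property. Let $\phi\in\QQ$, let $N\ge N_m$ be dyadic, and assume that $\|P_{>N}\phi\|_\QQ\le1$. Let $u=S(t)\phi+v$ solve \eqref{WNLS} on $[0,t_0]$, with
\[
\|P_{\le N}u(t_0)\|_{L^2}\le2m\qquad\text{and}\qquad\|P_{>N}v(t_0)\|_{H_N}\le\delta_m.
\]
Then $u$ extends up to the time $t_1=t_0+c_m/\log N$, and $\|P_{>N}v(t_1)\|_{H_N}\le A_m$.
\end{proposition}

\begin{proof}
Let $c_m=c(2m)$ be the constant of Proposition \ref{prop:HK}, and let $I=[t_0,t_1]$. Let $U$ be the smooth solution of the Wick ordered equation with $U(t_0)=P_{\le N}u(t_0)$. Then $\|U\|_{L^4(I\times\T^2)}\le C(2m)$.

We first bound $U$ in $Z_N$. For $J=[a,b]\subset I$, set
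\[
X(J)=\|U\|_{Y(J)}+N^{-1}\|\nabla U\|_{Y(J)}.
\]
Since $|I|\le1/\log(N^2)$, the estimates of Section \ref{sec:local} apply with $N^2$ in place of $N$. By \eqref{Str2}, on $J$ we have
\[
\|U\|_{W_{N^2}}\les\|U\|_{L^4(J\times\T^2)}+\sum_{K>N^2}(K/N^2)^{3s/8}K^{-1}\|\nabla U\|_{Y(J)}
\les\|U\|_{L^4(J\times\T^2)}+N^{-1}X(J).
\]
Apply \eqref{tri1} to the equations for $U$ and $\nabla U$, placing the differentiated factor in $Y$. This gives
\[
X(J)\le X(\{a\})+C\big(\|U\|_{L^4(J\times\T^2)}+N^{-1}X(J)\big)^2X(J).
\]
Divide $I$ into $\nu=O_m(1)$ intervals on each of which $C\|U\|_{L^4}^2\le\frac1{16}$. We have $X(\{t_0\})\le3m$, and $X([a,b])$ is continuous in $b$ because $U$ is smooth. If $N\gg2^\nu m$, a continuity argument gives $X(J)\le2X(\{a\})$ on each of these intervals in turn. Therefore
\[
\|U\|_{Z_N}\les X(I)\les_m1.
\]
Let $A=A(m)\ge1$ be a bound for $\|U\|_{Z_N}$.

Let $\zeta$ be as in \eqref{split}, and put $y_0=u(t_0)-\zeta(t_0)=U(t_0)+P_{>N}v(t_0)$. The error in Lemma \ref{lem:pert} is
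\[
e=S(t-t_0)P_{>N}v(t_0)-i\I\big[\NN(U+\zeta)-\NN(U)\big].
\]
By Lemma \ref{lem:rough}, $\|e\|_{Z_N}\le\delta_m+CA^2N^{-\eta}$. If $\delta_m$ is small and $N_m$ is large, then Lemma \ref{lem:pert} yields a solution $y$ of \eqref{yeq} on $I$ with $\|y\|_{Z_N}\le A+1$. The function $y+\zeta$ extends $u$. Since $P_{>N}v=P_{>N}y$, we may take $A_m=A+1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:det}}

Let $C_s=\big(\sum_{j\ge1}2^{-2js}(1+j)^2\big)^{1/2}$. After decreasing $\delta_m$, we may assume that $C_s\delta_m\le1$. Choose dyadic numbers $B_m\ge2$ with
\begin{equation}\label{B}
B_m^{-s}A_m\le\min(\delta_m,\delta_{m+1}).
\end{equation}

We first construct $\mm$. Fix a dyadic $R_1\ge N_1$. Given $R_m$, let $R_{m+1}=B_m^{J_m}R_m$, where the integer $J_m\ge1$ is so large that $R_{m+1}\ge\max(N_{m+1},e^{m+1})$ and
\begin{equation}\label{harm}
\sum_{j=0}^{J_m-1}\frac{c_m}{\log(B_m^jR_m)}\ge1.
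\end{equation}
Such a $J_m$ exists because the harmonic series diverges. Put $\mm(N)=m$ for $R_m\le N<R_{m+1}$, and $\mm(N)=1$ for $N<R_1$. This function depends only on $s$. It is nondecreasing and unbounded, and it satisfies $\mm(N)\le1+\log N$ and $\mm(2^jN)\le\mm(N)+j$.

Now let $\phi$ satisfy \eqref{hyp}, so that $\phi\in\QQ$. Choose $m_0$ such that
\[
\|P_{>N}\phi\|_\QQ\le1\quad\text{and}\quad\|P_{\le N}\phi\|_{L^2}\le\mm(N)
\qquad\text{for all }N\ge R_{m_0}.
\]
Call a pair $(t,N)$ \emph{good} if the solution exists on $[0,t]$ and
\[
\|P_{>N}v(t)\|_{H_N}\le\delta_{\mm(N)}.
\]
The pair $(0,R_{m_0})$ is good, since $v(0)=0$.

Suppose that $(t,N)$ is good, where $N=B_m^jR_m$ with $m\ge m_0$ and $0\le j<J_m$. Then $\mm(N)=m$, and \eqref{mass} gives
\[
\|P_{\le N}u(t)\|_{L^2}^2\le m^2+2\delta_mC_sm\le4m^2.
\]
By Proposition \ref{prop:step}, the solution extends to $t'=t+c_m/\log N$. With $N'=B_mN$, we have
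\[
\|P_{>N'}v(t')\|_{H_{N'}}\le B_m^{-s}\|P_{>N}v(t')\|_{H_N}\le B_m^{-s}A_m.
\]
Since $\mm(N')\in\{m,m+1\}$, \eqref{B} shows that $(t',N')$ is good.

By \eqref{harm}, the time increases by at least one while $N$ passes from $R_m$ to $R_{m+1}$. This happens for every $m\ge m_0$, so the solution exists on $[0,\infty)$. Uniqueness and the convergence of the mollified solutions follow from Proposition \ref{prop:stab}. Finally, \eqref{hyp} is invariant under $\phi\mapsto\cj\phi$, so the symmetry $u(t)\mapsto\cj{u(-t)}$ gives the result for negative times. \qed

\subsection{Proofs of Theorems \ref{thm:L2} and \ref{thm:inf}}

\begin{proof}[Proof of Theorem \ref{thm:inf}]
Let $\mm$ be the function of Theorem \ref{thm:det}. Since $4s<\frac{2\alpha-1}4$ and $\mm(N)\le1+\log N$, Proposition \ref{prop:random} gives the first condition in \eqref{hyp} almost surely.

For the second, let $L_j$ be the largest dyadic number with $\mm(L_j)\le2^j$. By Markov's inequality,
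\[
\mathbb P\big(\|P_{\le L_j}u_0^\omega\|_{L^2}>2^{j-1}\big)\les4^{-j}\mm(L_j)\le2^{-j}.
\]
Almost surely, only finitely many of these events occur. For large $j$ and $L_{j-1}<N\le L_j$, we then have $\|P_{\le N}u_0^\omega\|_{L^2}\le2^{j-1}<\mm(N)$. Hence Theorem \ref{thm:det} applies. The convergence statement follows because $\rho_k*u_0^\omega\to u_0^\omega$ in $H^{-s}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L2}]
Let $z=S(t)u_0^\omega$. By independence, $\E|z(t,x)|^4\les(\sum|a_n|^2)^2$. Hence $z\in C(\R;L^2)\cap L^4_{\rm loc}$ almost surely. As in the previous proof, Theorem \ref{thm:det} applies almost surely and gives a global solution $z+v$ of \eqref{WNLS}. Set
\[
u=e^{-2it\|u_0^\omega\|_{L^2}^2}(z+v).
\]
The smooth solution of \eqref{NLS} with data $\rho_k*u_0^\omega$ is
\[
e^{-2it\|\rho_k*u_0^\omega\|_{L^2}^2}(\rho_k*z+v^k),
\]
where $v^k\to v$ in $Y^s(I)$. Since $Y^s(I)\subset L^4(I\times\T^2)$ by \eqref{Str}, these solutions converge to $u$ in $C(I;L^2)\cap L^4(I\times\T^2)$. In particular, $u$ solves \eqref{NLS} in the sense of distributions.

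Let $\tilde u$ be any solution in the stated class. As $R\to\infty$, we have $P_{\le R}\tilde u\to\tilde u$ in $L^4_{\rm loc}$, and so
\[
\partial_t\|P_{\le R}\tilde u\|_{L^2}^2=2\operatorname{Im}\jb{|\tilde u|^2\tilde u,P_{\le R}\tilde u}\longrightarrow0
\qquad\text{in }L^1_{\rm loc}(\R).
\]
Thus $\tilde u$ conserves mass. It follows that $e^{2it\|u_0^\omega\|_{L^2}^2}\tilde u$ solves \eqref{WNLS} in the sense of \eqref{sol}. By the uniqueness in Theorem \ref{thm:det}, $\tilde u=u$.
\end{proof}

\end{document}
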